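\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bv}[1]{\mathbf{#1}}
\newcommand{\tv}[1]{\widetilde{\mathbf{#1}}}
\newcommand{\ot}{\widetilde{O}}
\newcommand{\bPi}{\boldsymbol{\Pi}}
\newcommand{\bTh}{\boldsymbol{\Theta}}
\DeclareMathOperator{\nneg}{neg}
\DeclareMathOperator{\MM}{MM}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Faster Dynamic Eigenvalue Computation via\\ Shift-and-Invert Slicing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to maintain eigenvalues of a symmetric $\bv A\in\R^{n\times n}$ with $\|\bv A\|\le1$ to error $\epsilon$ while its entries are changed one at a time. Our algorithms are deterministic, times are amortized counts of arithmetic operations, and $\ot(\cdot)$ hides factors polylogarithmic in $n/\epsilon$.
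\begin{itemize}
\item \textbf{One Eigenvalue:} For any fixed $r$, we maintain $\lambda_r(\bv A)$ in time $\ot(n^{1.407})$ per update, with no gap assumption. This matches the bound for dynamic matrix inverse, and any improvement would carry over to approximately inverting polynomially conditioned matrices. If $\lambda_r$ is separated by $1/\mathrm{poly}(n)$ from the other eigenvalues, we also output its eigenvector in time $\ot(n^{1.529})$.
\item \textbf{All Eigenvalues:} We maintain the entire spectrum in time $\ot(n^{1.582})$ per update.
\end{itemize}
The best earlier bound known to us at this accuracy is $\ot(n^2)$, even for $\lambda_1$. Our results settle the question, left open by work of Frandsen and Sankowski, of whether entry updates to the symmetric eigenvalue problem admit subquadratic time.

Following Garber et al., we reduce the eigenproblem to approximately solving a few shifted linear systems. The difficulty is that the shift must follow a moving eigenvalue, and changing it is an update of rank $n$. We show how to move the shift using only interpolation and updates of low rank.
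\end{abstract}

\section{Introduction}

Given a symmetric matrix $\bv A\in\R^{n\times n}$ whose entries change over time, the dynamic eigenvalue problem asks for its eigenvalues after each change. It includes maintaining the spectral norm or condition number of a matrix, and the algebraic connectivity of a graph under edge insertions and deletions.

The determinant and the inverse have had subquadratic update algorithms since 2004 \cite{San04}. For eigenvalues, Frandsen and Sankowski \cite{FS11} gave an $\ot(n^2)$ algorithm based on the characteristic polynomial. They proved a lower bound of $\Omega(n^2)$ for dense rank-one updates, but only $\Omega(n)$ for entry updates. The later subquadratic algorithm of \cite{BNS19} handles the largest eigenvalue and pays a factor polynomial in $1/\epsilon$.

In this work we show that, at high accuracy, any one eigenvalue can be maintained as quickly as the inverse, and that all of them can be maintained in subquadratic time.

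\subsection{Our Approach}

We start from the shift-and-invert framework of Garber, Hazan, Jin, Kakade, Musco, Netrapalli and Sidford \cite{GHJ16}. They reduce eigenvector computation to a few linear systems in $z\bv I-\bv A$, with $z$ close to the target eigenvalue. They find such a shift by repeatedly using the inverse at the previous one, and they prove that approximate solves suffice. A fast linear system solver then gives a fast eigensolver.

We would like to use a \emph{dynamic} solver in this reduction. However, one entry update can move the eigenvalue far from $z$. Replacing $z$ changes every diagonal entry and invalidates everything the solver has stored.

Our remedy rests on interlacing. For the next $m$ rank-one updates, $\lambda_r$ stays between the present values of $\lambda_{r+m}$ and $\lambda_{r-m}$. This window may be long, but it contains only $O(m)$ eigenvalues. We find a subspace of codimension $O(m)$ on which the shifted matrix is invertible for \emph{every} shift in the window, and invert it only there. We call the result a \emph{slice}. The partial inverse has no pole in the window, so its values at polylogarithmically many shifts determine it to high accuracy at all the others.

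We then show that a slice for $m$ updates can be obtained from a slice for $2m$ updates by a correction of rank $O(m)$. This gives a hierarchy of nested windows, in which the $m$-update slices are rebuilt every $m$ steps. Because the corrections have low rank, they can be stored lazily, as in dynamic inverse algorithms.

\subsection{Our Results}

Theorem~\ref{thm:one} maintains one eigenvalue, Theorem~\ref{thm:all} the whole spectrum, and Theorem~\ref{thm:vec} an explicit eigenvector. Each uses $\ot(n^{2.373})$ preprocessing time. Since the algorithms are deterministic, updates may depend on earlier outputs. Table~\ref{tab} compares the update times with previous work.

Applied to $\left(\begin{smallmatrix}0&\bv X\\ \bv X^\top&0\end{smallmatrix}\right)$, the results cover singular values of any square matrix $\bv X$. Thus the extreme singular values cost $\ot(n^{1.407})$ per update and the nuclear norm costs $\ot(n^{1.582})$. Applied to a scaled Laplacian, they give the algebraic connectivity in $\ot(n^{1.407})$ time per edge update.

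As in \cite{FS11,BNS19}, we count exact arithmetic operations. We do not analyze rounding. Our bounds are amortized, whereas the inverse algorithm of \cite{BNS19} has a worst-case guarantee.

\subsection{Previous Work}

\subsubsection*{Dynamic Eigenvalue Computation}

A symmetric matrix can be diagonalized from scratch in nearly matrix multiplication time \cite{Sob25}. A rank-one update takes $\ot(n^2)$ time, either through normal forms in the generic case \cite{FS11} or through the secular equation and the fast multipole method \cite{GE95}. Keeping the factors of the latter method in product form and periodically restarting suggests a bound of about $n^{1.69}$ for entry updates. We have not seen this stated, and all three of our bounds are smaller. Karczmarz and Sankowski \cite{KS23} use Frobenius forms of generic matrices to maintain graph distances.

Van den Brand, Nanongkai and Saranurak \cite{BNS19} maintain the inverse under entry updates and queries in $O(n^{1.407})$ time, and derive a low-accuracy algorithm for the largest eigenvalue. Adil and Saranurak \cite{AS24} obtain much faster low-accuracy updates for a positive semidefinite matrix that only decreases, against an oblivious adversary.

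\begin{table}[h]
\centering
\begin{tabular}{|l|l|l|}
\hline
\textbf{Algorithm}&\textbf{Output}&\textbf{Time per update}\\ \hline
Recomputation \cite{Sob25}&all eigenvalues&$\ot(n^{2.373})$\\ \hline
Rank-one updating \cite{GE95,FS11}&all eigenvalues&$\ot(n^2)$\\ \hline
Dynamic inverse \cite{BNS19}&largest eigenvalue&$n^{1.407}\,\mathrm{poly}(\log n,1/\epsilon)$\\ \hline
\textbf{Theorem~\ref{thm:one}}&any one eigenvalue&$\ot(n^{1.407})$\\ \hline
\textbf{Theorem~\ref{thm:all}}&all eigenvalues&$\ot(n^{1.582})$\\ \hline
\textbf{Theorem~\ref{thm:vec}}&one separated eigenvector&$\ot(n^{1.529})$\\ \hline
\end{tabular}
\caption{Algorithms supporting arbitrary entry updates to a symmetric matrix.}\label{tab}
\end{table}

\subsubsection*{Related Techniques}

Several of our ingredients are classical. Counting eigenvalues by the inertia of a shifted matrix is known as spectrum slicing \cite{GLS94}. Reducing a low-rank modification to a small shift-dependent matrix appears in \cite{AG88}, and multilevel elimination for eigenproblems in \cite{BL04}. Approximating distant poles by polynomials underlies the fast multipole method \cite{GR87}. Our rebuilding schedule follows \cite{BS80}, and our lazy storage follows \cite{San04,BNS19}. Our contribution is the hierarchy of slices, which lets these tools track a moving shift.

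\subsection{Paper Organization}
\begin{description}
\item[Section~\ref{sec:pre}] State the problem and the standard tools we use.
\item[Section~\ref{sec:frame}] Develop slices and prove that approximate inverses suffice.
\item[Section~\ref{sec:val}] Store the slices lazily, giving the eigenvalue bounds.
\item[Section~\ref{sec:vec}] Extract an eigenvector from the last slice.
\item[Section~\ref{sec:low}] Reduce dynamic inversion to maintaining one eigenvalue.
\end{description}

\section{Preliminaries}\label{sec:pre}

Matrices are bold, $\|\cdot\|$ is the spectral or Euclidean norm, and logarithms are base two. Eigenvalues of an $n\times n$ symmetric matrix are $\lambda_1\ge\dots\ge\lambda_n$. We set $\lambda_i=+\infty$ for $i\le0$ and $\lambda_i=-\infty$ for $i>n$. The number of negative eigenvalues is $\nneg(\bv X)$, so $\bv X\preceq\bv X'$ implies $\nneg(\bv X)\ge\nneg(\bv X')$.

\subsection{The Dynamic Problem}

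An update sets $\bv A_{ij}=\bv A_{ji}$ to a new value, and we are promised that $\|\bv A\|\le1$ throughout. Arithmetic, comparisons and square roots have unit cost.

A diagonal update has rank one. An off-diagonal update is a multiple of $(e_i+e_j)(e_i+e_j)^\top-(e_i-e_j)(e_i-e_j)^\top$. After scaling by $1/6$, it therefore suffices to handle \emph{steps}
\[
\bv A_t=\bv A_{t-1}+s_tu_tu_t^\top,\qquad s_t\in\{\pm1\},\quad\|u_t\|\le1,\quad\|\bv A_t\|\le\tfrac12,
\]
where $u_t$ has at most two nonzero entries. Let $N_t(z)$ be the number of eigenvalues of $\bv A_t$ greater than $z$. For every integer $i$, $N_t(z)\ge i$ if and only if $\lambda_i(\bv A_t)>z$. Weyl's inequalities give
\begin{equation}\label{eq:weyl}
\lambda_{i+m}(\bv A_t)\le\lambda_i(\bv A_{t'})\le\lambda_{i-m}(\bv A_t)\qquad\text{whenever }|t'-t|\le m.
\end{equation}

\subsection{Linear Algebra Tools}

Let $\bv X$ be a symmetric block matrix with $\bv X_{11}$ invertible. \emph{Eliminating} the first block leaves the Schur complement $\bv X/\bv X_{11}=\bv X_{22}-\bv X_{21}\bv X_{11}^{-1}\bv X_{12}$. We use three standard facts.
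\begin{itemize}
\item[(S1)] $\nneg(\bv X)=\nneg(\bv X_{11})+\nneg(\bv X/\bv X_{11})$. Also, $\bv X$ is invertible exactly when $\bv X/\bv X_{11}$ is, and then $(\bv X/\bv X_{11})^{-1}$ is the trailing block of $\bv X^{-1}$.
\item[(S2)] Eliminating two blocks in turn is the same as eliminating their union.
\item[(S3)] Along a differentiable path, $(\bv X/\bv X_{11})'=\bv L^\top\bv X'\bv L$, where $\bv L=\left(\begin{smallmatrix}-\bv X_{11}^{-1}\bv X_{12}\\ \bv I\end{smallmatrix}\right)$.
\end{itemize}

Let $\MM(a,b,c)$ be the cost of multiplying an $a\times b$ matrix by a $b\times c$ matrix. By blocking, multiplying one argument by $j\ge1$ increases this cost by a factor $O(j)$.

Fix $\omega=2.373$, which exceeds the matrix multiplication exponent. In $O(d^\omega)$ operations one can invert a $d\times d$ matrix and, for symmetric $\bv X$, find an invertible $\bv L$ with $\bv L^\top\bv X\bv L$ diagonal; see \cite[Chapter 16]{BCS97} and \cite{DP18}. This yields $\nneg(\bv X)$ and subspaces of maximum dimension on which $\bv X$ is positive or negative definite. It also yields orthonormal bases for a subspace and its complement: if $\bv X$ is an orthogonal projector, the nonzero columns of $\bv X\bv L$ are orthogonal and span its range.

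\subsection{Problem Parameters}

Assume $n\ge2$ and $\epsilon\le1$. Let $T$ be the power of two with $n\le T<2n$. We restart from the current matrix every $T$ steps, so we describe only times $0\le t<T$. Set
\[
\delta=\frac{\epsilon}{36\log T},\qquad K=\sqrt{4T/\delta},\qquad\Gamma=10T/\delta .
\]

\section{Algorithmic Framework}\label{sec:frame}

Section~\ref{sec:basics} turns each step into the addition of a row and column. Section~\ref{sec:slices} defines slices, and Section~\ref{sec:move} shows how to narrow them. Section~\ref{sec:interp} reduces a window to a few shifts. Section~\ref{sec:hier} assembles the algorithm and bounds its error.

\subsection{Shifted Matrix Basics}\label{sec:basics}

Let $\bv W_t=K[u_1,\dots,u_t]$ and $\bv D_t=K^2\diag(s_1,\dots,s_t)$. We work with the shifted matrix
\[
\bv B_t(z)=\begin{pmatrix}z\bv I-\bv A_0&\bv W_t\\ \bv W_t^\top&z\bv I+\bv D_t\end{pmatrix}=z\bv I-\bv H_t ,
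\]
where $\bv H_t$ is symmetric and independent of $z$. A step appends a row and column and changes no existing entry. Let $\ell_t$ be the number of negative signs among $s_1,\dots,s_t$.

\begin{lemma}[Bordering Preserves Counts]\label{lem:border}
For $|z|\le2$, eliminating the second block of $\bv B_t(z)$ leaves a matrix within $\delta$ of $z\bv I-\bv A_t$. Consequently
\[
N_t(z+\delta)\le\nneg(\bv B_t(z))-\ell_t\le N_t(z-\delta).
\]
\end{lemma}
\begin{proof}
Since $K^2\ge4$, the second block is invertible and has $\ell_t$ negative eigenvalues. Eliminating it leaves
\[
z\bv I-\bv A_0-\sum_{\tau\le t}\frac{u_\tau u_\tau^\top}{s_\tau+z/K^2}.
\]
For $s=\pm1$ and $|x|\le1/2$ we have $|1/(s+x)-s|\le2|x|$. The distance to $z\bv I-\bv A_t$ is thus at most $4T/K^2=\delta$. The counts follow from (S1).
\end{proof}

\subsection{Slices}\label{sec:slices}

\begin{definition}[Slice]
A slice at time $t_0$ consists of a closed interval $I\subseteq[-1,1]$ of positive length and an orthogonal matrix $[\bv E\ \bv F]$ of order $n+t_0$, such that $\bv E^\top\bv B_{t_0}(z)\bv E$ is invertible for all $z\in I^+:=I+[-3\delta,3\delta]$. Its \emph{window} is $I$ and its \emph{width} is the number of columns of $\bv F$. Its \emph{offset} is $c=\nneg(\bv E^\top\bv B_{t_0}(z)\bv E)$, which is constant on $I^+$.
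\end{definition}

The matrices $\bv E$ and $\bv F$ are used only in the analysis. The definition says that $\bv E^\top\bv H_{t_0}\bv E$ has no eigenvalue in $I^+$, so
\begin{equation}\label{eq:safe}
\|(\bv E^\top\bv B_{t_0}(z)\bv E)^{-1}\|\le\frac1{3\delta}\qquad\text{for }z\in I.
\end{equation}

To prepare for future steps, we attach $n$ extra variables, one per original coordinate:
\[
\widehat{\bv B}_t(z)=\begin{pmatrix}\bv B_t(z)&\bPi\\ \bPi^\top&0\end{pmatrix},\qquad \bPi=\begin{pmatrix}\bv I_n\\0\end{pmatrix}.
\]
For $|z|\le2$ we have $\|\widehat{\bv B}_t(z)\|\le3+K^2+K\sqrt T\le\Gamma$. Write the first block of $\widehat{\bv B}_{t_0}(z)$ in the basis $[\bv E\ \bv F]$ and eliminate $\bv E$. This leaves the \emph{reduced matrix}
\begin{equation}\label{eq:S}
\bv S(z)=\begin{pmatrix}\bv M(z)&\bv Y(z)^\top\\ \bv Y(z)&\bv G(z)\end{pmatrix}
=\begin{pmatrix}\bv F^\top\bv B_{t_0}(z)\bv F&\bv F^\top\bPi\\ \bPi^\top\bv F&0\end{pmatrix}-\bv C^\top(z\bv I-\bv E^\top\bv H_{t_0}\bv E)^{-1}\bv C .
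\end{equation}
Here $\bv C=[-\bv E^\top\bv H_{t_0}\bv F,\ \bv E^\top\bPi]$ does not depend on $z$, and $\|\bv C\|\le\Gamma$. If the width is $d$, then $\bv M$ is $d\times d$, $\bv Y$ is $n\times d$, and $\bv G$ is $n\times n$.

Now let $t\ge t_0$, and let $\bv W,\bv D$ be the parts of $\bv W_t,\bv D_t$ belonging to steps $t_0+1,\dots,t$. On the old coordinates, the new columns of $\bv B_t$ equal $\bPi\bv W$. Hence eliminating $\bv E$, padded with zeros, from $\widehat{\bv B}_t(z)$ leaves
\begin{equation}\label{eq:ext}
\bv S^+=\begin{pmatrix}\bv M^+&\bv Y^{+\top}\\ \bv Y^+&\bv G\end{pmatrix},\quad
\bv M^+=\begin{pmatrix}\bv M&\bv Y^\top\bv W\\ \bv W^\top\bv Y&z\bv I+\bv D+\bv W^\top\bv G\bv W\end{pmatrix},\quad
\bv Y^+=[\bv Y,\ \bv G\bv W].
\end{equation}
In particular, $\bv M^+(z)$ is the result of eliminating $\bv E$ from $\bv B_t(z)$.

In the next three lemmas we assume that for each $z\in I$ we can obtain a symmetric $\tv M^+(z)$ with $\|\tv M^+(z)-\bv M^+(z)\|\le\delta$.

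\begin{lemma}[Counting from a Slice]\label{lem:count}
For $z\le z'$ in $I^+$ we have $\bv M^+(z')\succeq\bv M^+(z)+(z'-z)\bv I$. For $z\in I$ and $|\theta|\le2\delta$,
\[
N_t(z+4\delta)\le c-\ell_t+\nneg(\tv M^+(z)+\theta\bv I)\le N_t(z-4\delta).
\]
\end{lemma}
\begin{proof}
The derivative of $\bv B_t(z)$ is $\bv I$. By (S3) the derivative of $\bv M^+(z)$ is $\bv L^\top\bv L\succeq\bv I$, which proves the first claim. It follows that
\[
\bv M^+(z-3\delta)\preceq\tv M^+(z)+\theta\bv I\preceq\bv M^+(z+3\delta).
\]
By (S1), $c+\nneg(\bv M^+(z\pm3\delta))=\nneg(\bv B_t(z\pm3\delta))$. Now apply Lemma~\ref{lem:border}.
\end{proof}

\subsection{Moving the Shift}\label{sec:move}

We first use a slice to find better shifts. Let $\pi_I(x)$ denote the point of $I$ nearest to $x\in[-\infty,\infty]$.

\begin{lemma}[Locating an Eigenvalue]\label{lem:locate}
For any integer $i$, using $O(\log(1/\delta))$ values of $\nneg(\tv M^+(z))$ we can find a point of $I$ within $5\delta$ of $\pi_I(\lambda_i(\bv A_t))$. We call this point $\mathrm{locate}(i)$.
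\end{lemma}
\begin{proof}
Let $z\in I$. By Lemma~\ref{lem:count}, if $c-\ell_t+\nneg(\tv M^+(z))\ge i$ then $\lambda_i>z-4\delta$, and otherwise $\lambda_i\le z+4\delta$. Since $z\in I$, the same inequality holds for $\pi_I(\lambda_i)$. Bisecting $I$ with this test keeps the current interval within $4\delta$ of $\pi_I(\lambda_i)$. Stop when its length is at most $\delta$.
\end{proof}

The next lemma is the main step. It narrows the window and reduces the width to roughly the number of eigenvalues in the new window. It works entirely with the small matrix $\tv M^+$.

\begin{lemma}[Refining a Slice]\label{lem:refine}
Let $a,b\in I$ with $b-a>6\delta$. Let $V_+$ be a subspace of maximum dimension on which $\tv M^+(a)-\delta\bv I$ is positive definite. Let $V_-$ be one on which $\tv M^+(b)+\delta\bv I$ is negative definite. Take an orthogonal matrix $[\bv Q_e\ \bv Q_f]$ with $\bv Q_e$ spanning $V_++V_-$, and put $\bv F^+=\diag(\bv F,\bv I_{t-t_0})$. Then
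\[
I_{\rm new}=[a+3\delta,b-3\delta],\qquad\bv E_{\rm new}=[\bv E,\ \bv F^+\bv Q_e],\qquad\bv F_{\rm new}=\bv F^+\bv Q_f
\]
is a slice at time $t$. Its offset is $c+\dim V_-$ and its width is at most $N_t(a-4\delta)-N_t(b+4\delta)$.
\end{lemma}
\begin{proof}
For $z\in[a,b]$, Lemma~\ref{lem:count} gives
\[
\tv M^+(a)-\delta\bv I\preceq\bv M^+(z)\preceq\tv M^+(b)+\delta\bv I.
\]
So $\bv M^+(z)$ is positive definite on $V_+$ and negative definite on $V_-$. In particular $V_+\cap V_-=\{0\}$. The matrix $\bv P(z)=\bv Q_e^\top\bv M^+(z)\bv Q_e$ has at least $\dim V_+$ positive and at least $\dim V_-$ negative eigenvalues. These numbers sum to its order, so it is invertible with exactly $\dim V_-$ negative eigenvalues.

Eliminating $\bv E$ from $\bv E_{\rm new}^\top\bv B_t(z)\bv E_{\rm new}$ leaves $\bv P(z)$. Since $I_{\rm new}^+=[a,b]$, (S1) shows that we have a slice with the stated offset.

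The codimension of $V_+$ is the number of eigenvalues of $\tv M^+(a)$ that are at most $\delta$. The new width is therefore at most
\[
\nneg(\tv M^+(a)-2\delta\bv I)-\nneg(\tv M^+(b)+\delta\bv I).
\]
Applying Lemma~\ref{lem:count} to both terms completes the proof.
\end{proof}

By (S2), the new reduced matrix is obtained from $\bv S^+$ by eliminating $\bv Q_e$. With $\bv Q=\bv Q_f-\bv Q_e\bv P^{-1}\bv Q_e^\top\bv M^+\bv Q_f$, this reads
\begin{equation}\label{eq:elim}
\bv M_{\rm new}=\bv Q_f^\top\bv M^+\bv Q,\qquad\bv Y_{\rm new}=\bv Y^+\bv Q,\qquad
\bv G_{\rm new}=\bv G-(\bv Y^+\bv Q_e)\bv P^{-1}(\bv Y^+\bv Q_e)^\top .
\end{equation}

\subsection{Approximate Inverses}\label{sec:interp}

\begin{lemma}[A Few Shifts Suffice]\label{lem:interp}
Given a window $I$ and $q\ge2$, there is a set $\Sigma\subset I$ of $O(q\log(1/\delta))$ shifts with the following property. For each $z\in I$ there are weights $w_\sigma(z)$ with $\sum_{\sigma\in\Sigma}|w_\sigma(z)|\le2q$, such that every slice with window $I$ satisfies
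\[
\Big\|\bv S(z)-\sum_{\sigma\in\Sigma}w_\sigma(z)\bv S(\sigma)\Big\|\le\Gamma^33^{-q}.
\]
\end{lemma}
\begin{proof}
Cut $I$ at its midpoint. Cut each half at distances $3\delta(2^j-1)$, $j\ge1$, from its outer endpoint. This gives $O(\log(1/\delta))$ pieces, each no longer than its distance from $\R\setminus I^+$.

Map a piece affinely onto $[-1,1]$, writing $\hat x$ for the image of $x$. Take as its shifts the points mapped to the roots of the Chebyshev polynomial $\mathsf T_q$. For $z$ in this piece, use the Lagrange weights
\[
w_\sigma(z)=\frac1q\Big(1+2\sum_{j=1}^{q-1}\mathsf T_j(\hat\sigma)\mathsf T_j(\hat z)\Big)
\]
on these $q$ shifts and zero on all others. Each weight is at most $2$ in absolute value.

The first term on the right of \eqref{eq:S} is affine in $z$ and is reproduced exactly. For the second, let $\mu$ be an eigenvalue of $\bv E^\top\bv H_{t_0}\bv E$. Then $|\hat\mu|\ge3$ and $|z-\mu|\ge3\delta$. The interpolant of $1/(z-\mu)$ is the polynomial
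\[
\frac{1-\mathsf T_q(\hat z)/\mathsf T_q(\hat\mu)}{z-\mu}.
\]
As $|\mathsf T_q(\hat\mu)|\ge3^q$, its error is at most $3^{-q}/(3\delta)$. The total error is at most $\|\bv C\|^23^{-q}/(3\delta)\le\Gamma^33^{-q}$.
\end{proof}

We take $q$ to be a power of two, so the shifts can be computed with square roots.

\subsection{The Hierarchy of Slices}\label{sec:hier}

Let $\mathcal R\subseteq\{1,\dots,n\}$ be the set of indices whose eigenvalues we want. For each \emph{size} $m=T,T/2,\dots,1$, we keep a node for every block $J=\{im+1,\dots,(i+1)m\}$ that meets $\mathcal R$. Its parent is the node of size $2m$ whose block contains $J$. A node is either \emph{open}, holding a slice and an approximation $\tv S(z)$ to its reduced matrix, or \emph{closed}, holding a single point that we treat as its window.

The root is the slice at time $0$ with window $[-1,1]$, $\bv E$ empty and $\bv F=\bv I$. Its reduced matrix is known exactly: $\bv M=z\bv I-\bv A_0$, $\bv Y=\bv I$ and $\bv G=0$.

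At time $t$, for each size $m<T$ dividing $t$, in decreasing order, we rebuild all nodes of size $m$. A node whose parent is closed copies the parent's point. Otherwise we form $\tv S^+$ from the parent's $\tv S$ by \eqref{eq:ext} and proceed as follows.
\begin{enumerate}
\item In the parent's slice, compute $\tilde\alpha=\mathrm{locate}(\max J+m)$ and $\tilde\beta=\mathrm{locate}(\min J-m)$.
\item If $\tilde\beta-\tilde\alpha\le26\delta$, close the node with the point $\tilde\alpha$.
\item Otherwise apply Lemma~\ref{lem:refine} with $a=\tilde\alpha+10\delta$ and $b=\tilde\beta-10\delta$. At each shift of the new window, define the new $\tv S$ by applying \eqref{eq:elim} to $\tv S^+$. Elsewhere in the window, define it by the weights of Lemma~\ref{lem:interp}.
\end{enumerate}
Finally, for each $r\in\mathcal R$, we output the point of the leaf $\{r\}$ if it is closed, and $\mathrm{locate}(r)$ in its slice if it is open.

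\begin{theorem}[Approximate Shift-and-Invert Slicing]\label{thm:correct}
For some $q=O(\log T\log\Gamma)$, the procedure is well defined, and every node of size $m$, block $J$ and depth $j$ satisfies the following until it is next rebuilt.
\begin{itemize}
\item If it is open, then $\|\tv S^+(z)-\bv S^+(z)\|\le\delta$ on its window, and its width is at most $3m-2$.
\item For each $r\in J\cap\mathcal R$, the current $\lambda_r$ is within $31j\delta$ of its window.
\end{itemize}
Consequently, every output has error at most $\epsilon$.
\end{theorem}
\begin{proof}
Put $\eta_j=(3q\Gamma^{10})^j3^{-q}$. Choose $q$ so that $\Gamma^2\eta_j\le\delta$ for all $j\le\log T$. A sufficiently large multiple of $\log T\log\Gamma$ works. We prove the claims by induction on depth, together with the bound $\|\tv S-\bv S\|\le\eta_j$. They hold at the root and pass directly from a closed node to its children. So consider a child, built at time $t$, of an open node at depth $j$ with window $I$.

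\emph{Accuracy.} The map \eqref{eq:ext} multiplies errors by at most $1+\|\bv W\|^2\le\Gamma^2$. The parent therefore has $\|\tv S^+-\bv S^+\|\le\Gamma^2\eta_j\le\delta$, and Lemmas~\ref{lem:count}--\ref{lem:refine} apply.

Suppose the child is open, and let $\sigma$ be one of its shifts. By (S1), $\bv P(\sigma)^{-1}$ is a block of $(\bv E_{\rm new}^\top\bv B_t(\sigma)\bv E_{\rm new})^{-1}$. By \eqref{eq:safe} it has norm at most $1/(3\delta)$. Also $\|\bv S^+(\sigma)\|\le\Gamma+\Gamma^2/(3\delta)$. Hence every matrix on the segment from $\bv S^+(\sigma)$ to $\tv S^+(\sigma)$ has norm at most $\Gamma^3$, and its $\bv Q_e$ block has an inverse of norm at most $1/(2\delta)$.

Along this segment, the matrix $\bv L$ in (S3) has norm at most $1+\Gamma^3/(2\delta)\le\Gamma^4$. The child's error at $\sigma$ is thus at most $\Gamma^{10}\eta_j$. By Lemma~\ref{lem:interp}, its error anywhere in its window is at most
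\[
2q\Gamma^{10}\eta_j+\Gamma^33^{-q}\le\eta_{j+1}.
\]
Its extensions then have error at most $\Gamma^2\eta_{j+1}\le\delta$.

\emph{Width.} Let $\alpha=\lambda_{\max J+m}(\bv A_t)$ and $\beta=\lambda_{\min J-m}(\bv A_t)$. If the child is open then $\pi_I(\alpha)<\pi_I(\beta)$, which forces $\alpha\le\pi_I(\alpha)$ and $\beta\ge\pi_I(\beta)$. By Lemma~\ref{lem:locate}, $a-4\delta>\alpha$ and $b+4\delta<\beta$. Lemma~\ref{lem:refine} bounds the width by
\[
(\max J+m-1)-(\min J-m)=3m-2 .
\]

\emph{Tracking.} Let $r\in J\cap\mathcal R$ and $t\le t'<t+m$. The parent is unchanged during these times, so $x=\pi_I(\lambda_r(\bv A_{t'}))$ is within $31j\delta$ of $\lambda_r(\bv A_{t'})$. By \eqref{eq:weyl}, $\alpha\le\lambda_r(\bv A_{t'})\le\beta$. Therefore $x\in[\tilde\alpha-5\delta,\tilde\beta+5\delta]$. If the child is closed, $x$ is within $31\delta$ of $\tilde\alpha$. If it is open, $x$ is within $18\delta$ of its window $[\tilde\alpha+13\delta,\tilde\beta-13\delta]$. This completes the induction.

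The leaves have depth $\log T$, so each output has error at most $31\delta\log T+5\delta\le\epsilon$.
\end{proof}

\section{Dynamic Eigenvalue Computation}\label{sec:val}

Forming $\tv G$ at every node would cost $\Omega(n^2)$ per step. In Section~\ref{sec:lazy} we evaluate only the entries we need. The values are exactly those defined in Section~\ref{sec:hier}, so no further error arises. Section~\ref{sec:times} derives the running times.

We consider two settings. In the \emph{path setting} $\mathcal R$ is a single index, and in the \emph{tree setting} $\mathcal R=\{1,\dots,n\}$. Choose powers of two $k\le h\le T$, with $h=T$ in the tree setting. Let $\nu(m)$ be the number of nodes of size $m$. It is $1$ for the path and at most $T/m$ for the tree. In both settings,
\begin{equation}\label{eq:nu}
\nu(m)\,m\le h\qquad\text{for }m\le h .
\end{equation}

\subsection{Lazy Solver}\label{sec:lazy}

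Let $v$ be an open node of size $m$ with parent $p$. The matrix $\bv W$ used to build $v$ has at most $m$ columns. Its nonzero rows form a set $C_m$ of at most $2m$ indices. Both $\bv W$ and $C_m$ are the same for all nodes of size $m$. By Theorem~\ref{thm:correct}, $\tv M^+$ has order at most $7m$.

For each shift $\sigma$ of $v$, equations \eqref{eq:ext} and \eqref{eq:elim} take the form
\begin{align}
[\tv Y_v(\sigma),\ \bv X_v(\sigma),\ \bv Z_v(\sigma)]&=[\tv Y_p(\sigma),\ \tv G_p(\sigma)\bv W]\,\bTh_v(\sigma),\label{eq:tall}\\
\tv G_v(\sigma)&=\tv G_p(\sigma)-\bv X_v(\sigma)\bv Z_v(\sigma)^\top .\label{eq:square}
\end{align}
Here $\bTh_v=[\tv Q,\ \bv Q_e,\ \bv Q_e\tv P^{-1}]$ is an $O(m)\times O(m)$ matrix computed from $\tv M^+$. Each parent quantity is a known combination of $q$ values at the parent's own shifts. We call the three matrices on the left of \eqref{eq:tall} the \emph{tall matrices} of $v$.

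Let $U$ be the union of the supports of $u_\tau$ for $k\lfloor t/k\rfloor<\tau\le t$. Then $|U|\le2k$. For $m<k$ we have $C_m\subseteq U$, since the parent was built no earlier than time $k\lfloor t/k\rfloor$.

Every open node stores its window, its offset and the sparse matrix $\bv W$. At each shift it stores $\tv M_v$ and $\bTh_v$, together with:
\begin{itemize}
\item its tall matrices and $\tv G_v$, if $m\ge h$;
\item its tall matrices, if $k\le m<h$;
\item the rows of its tall matrices indexed by $U$, if $m<k$.
\end{itemize}

\begin{lemma}[Block Queries]\label{lem:block}
Let $m\le h$. Suppose the rows in $R\cup C$ of the tall matrices are stored at all open nodes with size in $[m,h)$. Then the submatrices $\tv G_v(\sigma)[R,C]$, for all open nodes $v$ of size $m$ and all their shifts, can be computed in time
\[
\ot\Big(\sum_{m\le m'\le h}\nu(m')\MM(|R|,m',|C|)\Big)\le\ot(|R|\,h\,|C|),
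\]
where the sum is over powers of two.
\end{lemma}
\begin{proof}
Read the submatrices at size $h$ and work downwards. At a node of size $m'$, interpolate the parent's submatrices and apply \eqref{eq:square} to rows $R$ and columns $C$. This takes one product with inner dimension $O(m')$ per shift. The last inequality follows from schoolbook multiplication and \eqref{eq:nu}.
\end{proof}

\begin{theorem}[Cost of the Lazy Solver]\label{thm:cost}
After $\ot(n^\omega)$ preprocessing, the procedure of Section~\ref{sec:hier} can be run in amortized time per step
\begin{align*}
&\ot\Big(n^{\omega-1}+hk+\frac{\MM(n,h,k)}k+\frac{\MM(n,h,n)}h\Big)&&\text{in the path setting,}\\
&\ot\Big(n^{\omega-1}+nk+\frac{n\,\MM(n,k,k)}{k^2}\Big)&&\text{in the tree setting.}
\end{align*}
\end{theorem}
\begin{proof}
\emph{New rows.} If $k$ divides $t$, then $U$ becomes empty and all nodes of size at most $k$ are about to be rebuilt. Otherwise at most two indices $i$ join $U$. Before any rebuilding, we compute row $i$ of the tall matrices for sizes $m=k/2,\dots,1$ in that order.

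By \eqref{eq:tall}, this needs row $i$ of $\tv Y_p$, which is already available, and $\tv G_p[\{i\},C_m]$. Lemma~\ref{lem:block} supplies the latter for all parents in time $\ot(hm)$. Multiplying by $\bTh_v$ costs $\ot(\nu(m)m^2)=\ot(hm)$. The total per step is $\ot(hk)$.

\emph{Rebuilding size $m$.} Let $R=\{1,\dots,n\}$ if $m\ge k$, and $R=U$ otherwise. In both cases $C_m\subseteq R$. We do the following.
\begin{enumerate}
\item Obtain $\tv G_p[R,C_m]$ for all parents. Use Lemma~\ref{lem:block} if $m<h$, and read it from storage otherwise. By interpolation and \eqref{eq:ext}, any $\tv M^+(z)$ can now be formed in time $\ot(m^2)$.
\item At each node, run the two bisections. If the node is open, compute $\bv Q_e,\bv Q_f$ and the matrices $\tv M_v,\bTh_v$. This costs $\ot(m^\omega)$ per node.
\item Compute rows $R$ of the tall matrices by \eqref{eq:tall}, at cost $\ot(\MM(|R|,m,m))$ per node.
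\item If $m\ge h$, compute $\tv G_v$ by \eqref{eq:square}, at cost $\ot(\MM(n,m,n))$.
\end{enumerate}
This happens once every $m$ steps. Item 2 contributes $\ot(\nu(m)m^{\omega-1})=\ot(n^{\omega-1})$ per step. For $m<k$, items 1 and 3 cost $\ot(khm)$ by \eqref{eq:nu}, which is $\ot(hk)$ per step.

For $m\ge k$ we treat the settings separately. In the path setting, the remaining cost per step is
\[
\ot\Big(\frac{\MM(n,h,m)}m\Big)\le\ot\Big(\frac{\MM(n,h,k)}k\Big)\qquad\text{if }k\le m<h,
\]
and
\[
\ot\Big(\frac{\MM(n,m,n)}m\Big)\le\ot\Big(\frac{\MM(n,h,n)}h\Big)\qquad\text{if }m\ge h.
\]
In the tree setting, item 4 never occurs below the root. Each term in Lemma~\ref{lem:block} is at most $(T/m')\MM(n,m',2m)=O((T/m)\MM(n,m,m))$. The same bound covers item 3. The cost per step is therefore
\[
\ot\Big(\frac{n\,\MM(n,m,m)}{m^2}\Big)\le\ot\Big(\frac{n\,\MM(n,k,k)}{k^2}\Big).
\]

There are $O(\log n)$ sizes, and each output costs $\ot(1)$. At time $0$ the sets $U$ and $C_m$ are empty, so item 1 is free and the other items cost $\ot(n^\omega)$ in total. Restarting every $T$ steps adds $\ot(n^{\omega-1})$ per step.
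\end{proof}

\subsection{Update Times}\label{sec:times}

\begin{theorem}[One Eigenvalue]\label{thm:one}
Fix $r\in\{1,\dots,n\}$ and $\epsilon\in(0,1]$. Let a symmetric $\bv A\in\R^{n\times n}$ undergo entry updates with $\|\bv A\|\le1$ throughout. There is a deterministic algorithm that outputs $\lambda_r(\bv A)$ to within $\epsilon$ after every update. It uses $\ot(n^\omega)$ preprocessing time and $\ot(n^{1.407})$ amortized time per update.
\end{theorem}
\begin{proof}
Apply Theorems~\ref{thm:correct} and~\ref{thm:cost} in the path setting. The expression
\[
hk+\MM(n,h,k)/k+\MM(n,h,n)/h
\]
is the update time of the dynamic inverse algorithm of \cite{BNS19}. It is shown there to be $O(n^{1.407})$ for $k\approx n^{0.551}$ and $h\approx n^{0.855}$, using the rectangular multiplication bounds of \cite{LU18}. The term $n^{\omega-1}$ is smaller.
\end{proof}

\begin{theorem}[All Eigenvalues]\label{thm:all}
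Under the same assumptions, there is a deterministic algorithm that outputs all $n$ eigenvalues to within $\epsilon$ after every update. It uses $\ot(n^\omega)$ preprocessing time and $\ot(n^{1.582})$ amortized time per update.
\end{theorem}
\begin{proof}
Use the tree setting. Let $f(x)$ be the exponent of $k$ in $\MM(k^x,k,k)$. This function is convex \cite{LR83}, and $f(1.5)\le2.797$ and $f(2)\le3.252$ by \cite{LU18}. Hence $f(1.72)\le2.9972<3$. For $k=\Theta(n^{1/1.72})$ we get $\MM(n,k,k)=O(k^3)$. Theorem~\ref{thm:cost} then gives update time $\ot(nk)=\ot(n^{1.582})$.
\end{proof}

\section{Dynamic Eigenvector Computation}\label{sec:vec}

When $\lambda_r$ is separated from its neighbors, its leaf has width one. We show that the single column of $\bv Y$ is then the result of one shifted-and-inverted power step, and is close to the eigenvector.

\begin{theorem}[One Eigenvector]\label{thm:vec}
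In the setting of Theorem~\ref{thm:one}, let $g\in(0,1/2]$ be given. There is a deterministic algorithm with amortized update time $n^{1.529}\,\mathrm{polylog}(n/(\epsilon g))$ and the following guarantee. Whenever $\lambda_r(\bv A)$ is at distance at least $g$ from $\lambda_{r-1}(\bv A)$ and $\lambda_{r+1}(\bv A)$, it outputs a vector $\tilde y$ with $\sin\angle(\tilde y,v_r)\le\epsilon$, where $v_r$ is the corresponding eigenvector. No gap is needed at other times.
\end{theorem}
\begin{proof}
Use the path setting with accuracy $\epsilon g$, so that $\delta=\epsilon g/(36\log T)$. Take $k=1$, so all tall matrices are stored in full. Theorem~\ref{thm:cost} gives update time $\ot(n^{\omega-1}+nh+\MM(n,h,n)/h)$. For $h=\Theta(n^{0.529})$ we have $\MM(n,h,n)=O(nh^2)$ by \cite{LU18}, which gives the stated time.

\emph{The leaf is open.} Suppose the gap condition holds at time $t$, and write $\lambda=\lambda_r(\bv A_t)$. Put $g_j=g-18j\delta$, so $g_j\ge g/2$ for $j\le\log T$. We claim that the current node at depth $j$ is open and that its window contains $[\lambda-g_j,\lambda+g_j]$. This holds at the root because $|\lambda|\le1/2$.

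A node of size $m$ was built at most $m-1$ steps ago. By \eqref{eq:weyl}, its numbers $\alpha,\beta$ from the proof of Theorem~\ref{thm:correct} satisfy
\[
\alpha\le\lambda_{r+1}(\bv A_t)\le\lambda-g,\qquad\beta\ge\lambda_{r-1}(\bv A_t)\ge\lambda+g.
\]
If its parent satisfies the claim at depth $j$, then $\tilde\alpha\le\lambda-g_j+5\delta$ and $\tilde\beta\ge\lambda+g_j-5\delta$. As $g_j>18\delta$, the node is open. Its window contains $[\lambda-g_{j+1},\lambda+g_{j+1}]$, proving the claim.

\emph{Choosing the shift.} The leaf was built at time $t$ and has width at most one. By Lemma~\ref{lem:border}, $\nneg(\bv B_t(z))$ drops by one between $\lambda-2\delta$ and $\lambda+2\delta$. So $\bv M(z)$ is a scalar with a zero $\mu$ in that interval. Define
\[
x(z)=\bv F-\bv E(\bv E^\top\bv B_t(z)\bv E)^{-1}\bv E^\top\bv B_t(z)\bv F .
\]
Direct multiplication gives $\bv B_t(z)x(z)=\bv M(z)\bv F$ and $\bPi^\top x(z)=\bv Y(z)$. By (S3) and \eqref{eq:safe}, $\bv M'(z)=\|x(z)\|^2\in[1,\Gamma^4]$.

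Bisect the window on the sign of $\tv M(z)$, stopping once $|\tv M(z)|\le2\delta$. Until we stop, the signs of $\tv M$ and $\bv M$ agree, so the current interval contains $\mu$. We stop by the time its length is $\delta/\Gamma^4$, that is, after $O(\log\Gamma)$ rounds. At the final $z$ we have $|\bv M(z)|\le3\delta$, and hence $|z-\lambda|\le5\delta$. Output $\tilde y=\tv Y(z)$.

\emph{Error.} Write $x(z)=(y,x_2)$ with $y=\bv Y(z)$. Write $\bv B_t(z)x(z)=(\rho_1,\rho_2)$, a vector of norm at most $3\delta$. Then
\[
x_2=(z\bv I+\bv D_t)^{-1}(\rho_2-\bv W_t^\top y).
\]
We have $\|(z\bv I+\bv D_t)^{-1}\|\le2/K^2$ and $\|\bv W_t(z\bv I+\bv D_t)^{-1}\|\le\sqrt\delta\le1/6$. So $\|x_2\|\le\delta+\|y\|/6$. Since $\|x(z)\|\ge1$, it follows that $\|y\|\ge1/2$.

Substituting $x_2$ into the first block row and using Lemma~\ref{lem:border},
\[
\|(z\bv I-\bv A_t)y\|\le4\delta+\delta\|y\|\le9\delta\|y\| .
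\]
As $\|\tilde y-y\|\le\delta\le1/36$, we obtain $\|(z\bv I-\bv A_t)\tilde y\|\le14\delta\|\tilde y\|$. Every other eigenvalue is at least $g-5\delta$ from $z$. Therefore $\sin\angle(\tilde y,v_r)\le14\delta/(g-5\delta)\le\epsilon$.
\end{proof}

\section{Lower Bounds}\label{sec:low}

We finish by reversing the reduction. This is not an unconditional lower bound. It shows that a smaller exponent in Theorem~\ref{thm:one} would give the same exponent for approximate dynamic inversion of polynomially conditioned matrices.

\begin{theorem}[Inversion Reduces to One Eigenvalue]
Suppose any fixed eigenvalue can be maintained in amortized time $\ot(n^\gamma)$ per entry update. Let $\bv X\in\R^{n\times n}$ undergo entry updates with $\|\bv X\|\le1$ and $\|\bv X^{-1}\|\le\kappa$ throughout. Then updates, and queries for an entry of $\bv X^{-1}$ to error $O(\epsilon)$, can be supported in amortized time $n^\gamma\,\mathrm{polylog}(n\kappa/\epsilon)$. For positive definite $\bv X$, an algorithm for the largest eigenvalue suffices.
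\end{theorem}
\begin{proof}
Let $\bv J$ be symmetric with $\|\bv J\|\le1$, $\|\bv J^{-1}\|\le\kappa$ and exactly $r\ge1$ positive eigenvalues. Let $u$ be a unit vector with at most two nonzero entries, and put $\phi=u^\top\bv J^{-1}u$. For $y\in[\epsilon,\kappa]$ let $\bv J_y=\bv J-uu^\top/y$.

By interlacing, $\lambda_{r-1}(\bv J_y)>0>\lambda_{r+1}(\bv J_y)$. Since $\det\bv J_y=(1-\phi/y)\det\bv J$, the eigenvalue $\lambda_r(\bv J_y)$ has the sign of $y-\phi$. If $|y-\phi|\ge\epsilon$, the Sherman--Morrison formula gives
\[
\|\bv J_y^{-1}\|=\Big\|\bv J^{-1}+\frac{\bv J^{-1}uu^\top\bv J^{-1}}{y-\phi}\Big\|\le\frac{2\kappa^2}\epsilon .
\]
Maintain $\lambda_r$ of $(\epsilon/2)\bv J$ to accuracy $\epsilon^2/(8\kappa^2)$. We can pass to $(\epsilon/2)\bv J_y$ and back with $O(1)$ updates, keeping the norm at most one. This reveals the sign of $y-\phi$ whenever $|y-\phi|\ge\epsilon$. Bisection then finds $\max\{\phi,0\}$ to within $3\epsilon$ using $O(\log(2\kappa/\epsilon))$ updates.

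For general $\bv X$, take $\bv J=\left(\begin{smallmatrix}0&\bv X\\ \bv X^\top&0\end{smallmatrix}\right)$ and $r=n$. The vectors $u=(e_j,\pm e_i)/\sqrt2$ give $\phi=\pm(\bv X^{-1})_{ij}$. For positive definite $\bv X$, take $\bv J=\bv X$ and $r=n$, and note that $\lambda_n(\bv J_y)=-\lambda_1(-\bv J_y)$. Here $\phi>0$, and the vectors $e_i$ and $(e_i\pm e_j)/\sqrt2$ determine each entry.
\end{proof}

\begin{thebibliography}{GHJ+16}
\bibitem[AG88]{AG88} P. Arbenz and G. H. Golub. On the spectral decomposition of Hermitian matrices modified by low rank perturbations with applications. \emph{SIAM J. Matrix Anal. Appl.}, 1988.
\bibitem[AS24]{AS24} D. Adil and T. Saranurak. Decremental $(1+\epsilon)$-approximate maximum eigenvector: dynamic power method. arXiv preprint, 2024.
\bibitem[BCS97]{BCS97} P. B\"urgisser, M. Clausen and M. A. Shokrollahi. \emph{Algebraic Complexity Theory}. Springer, 1997.
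\bibitem[BL04]{BL04} J. K. Bennighof and R. B. Lehoucq. An automated multilevel substructuring method for eigenspace computation in linear elastodynamics. \emph{SIAM J. Sci. Comput.}, 2004.
\bibitem[BNS19]{BNS19} J. van den Brand, D. Nanongkai and T. Saranurak. Dynamic matrix inverse: improved algorithms and matching conditional lower bounds. \emph{FOCS}, 2019.
\bibitem[BS80]{BS80} J. L. Bentley and J. B. Saxe. Decomposable searching problems I: static-to-dynamic transformation. \emph{J. Algorithms}, 1980.
\bibitem[DP18]{DP18} J.-G. Dumas and C. Pernet. Symmetric indefinite triangular factorization revealing the rank profile matrix. \emph{ISSAC}, 2018.
\bibitem[FS11]{FS11} G. S. Frandsen and P. Sankowski. Dynamic normal forms and dynamic characteristic polynomial. \emph{Theoret. Comput. Sci.}, 2011.
\bibitem[GE95]{GE95} M. Gu and S. C. Eisenstat. A divide-and-conquer algorithm for the symmetric tridiagonal eigenproblem. \emph{SIAM J. Matrix Anal. Appl.}, 1995.
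\bibitem[GHJ+16]{GHJ16} D. Garber, E. Hazan, C. Jin, S. M. Kakade, C. Musco, P. Netrapalli and A. Sidford. Faster eigenvector computation via shift-and-invert preconditioning. \emph{ICML}, 2016.
\bibitem[GLS94]{GLS94} R. G. Grimes, J. G. Lewis and H. D. Simon. A shifted block Lanczos algorithm for solving sparse symmetric generalized eigenproblems. \emph{SIAM J. Matrix Anal. Appl.}, 1994.
\bibitem[GR87]{GR87} L. Greengard and V. Rokhlin. A fast algorithm for particle simulations. \emph{J. Comput. Phys.}, 1987.
\bibitem[KS23]{KS23} A. Karczmarz and P. Sankowski. Sensitivity and dynamic distance oracles via generic matrices and Frobenius form. \emph{FOCS}, 2023.
\bibitem[LR83]{LR83} G. Lotti and F. Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.}, 1983.
\bibitem[LU18]{LU18} F. Le Gall and F. Urrutia. Improved rectangular matrix multiplication using powers of the Coppersmith--Winograd tensor. \emph{SODA}, 2018.
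\bibitem[San04]{San04} P. Sankowski. Dynamic transitive closure via dynamic matrix inverse. \emph{FOCS}, 2004.
\bibitem[Sob25]{Sob25} A. Sobczyk. Deterministic complexity analysis of Hermitian eigenproblems. \emph{ICALP}, 2025.
\end{thebibliography}
\end{document}
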